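\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}

\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\osc{\operatorname{osc}}
\def\mcA{\mathcal{A}}
\def\mcD{\mathcal{D}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcR{\mathcal{R}}
\def\Z{\mathbb{Z}}
\numberwithin{equation}{section}

\begin{document}
\title[Self-similar diffusions without symmetry]{Existence of self-similar diffusions on fractal squares and cubes without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected fractal square other than the full square carries a local resistance form which is self-similar, with suitable weights, for an iterate of its defining maps. No symmetry or finite ramification is assumed, and the associated diffusion has sub-Gaussian heat kernel bounds. More generally, we determine which connected fractal cubes carry such a $p$-energy. The proof also applies to every connected post-critically finite self-similar set.
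\end{abstract}
\maketitle

\section{Introduction}
Analysis on a self-similar set starts from an energy that reproduces itself on the cells. Such energies were first obtained on the Sierpinski gasket and on nested fractals, see \cite{BP,Lin}. For post-critically finite (p.c.f.) sets, Kigami \cite{Ki1} reduced their construction to a fixed point problem in finite dimensions. Sabot \cite{Sa} showed that this problem is governed by the degenerate forms attached to certain equivalence relations on the boundary. There is a p.c.f. set for which no choice of weights works \cite{Pe2}. Nevertheless, Peirone \cite{Pe1} proved that suitable weights exist once the maps are replaced by their $n$-fold compositions, provided each boundary point is a fixed point lying in a single cell.

Much less is known when cells meet in infinite sets. Barlow and Bass \cite{BB1,BB2} and Kusuoka and Zhou \cite{KZ} treated Sierpinski carpets having the symmetries of the cube; see also \cite{BBKT,Os}. Later work covers unconstrained and pillow-type carpets \cite{CQ1,CQW}, $p$-energies \cite{Ki3,MS,Ya}, and anisotropic approximations of the standard carpet \cite{CCQ}. Throughout this work the space is symmetric, and symmetry is what allows one to compare conductances in different directions. Kigami's theory of conductive homogeneity \cite{Ki3} isolates the comparison as a hypothesis, but the hypothesis can fail, and so can existence with equal weights \cite{CQ2}. To our knowledge, it has remained open whether a carpet-like set with no symmetry carries a self-similar diffusion at all.

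We answer this question for all fractal squares. Fix integers $d\geq1$, $b\geq2$ and a set $\mcD\subset\{0,\dots,b-1\}^d$ with $\#\mcD\geq2$. The attractor $K$ of the maps
\[F_i(x)=(x+i)/b,\qquad i\in\mcD,\]
is a \emph{fractal cube}, or a \emph{fractal square} if $d=2$. We put $W_k=\mcD^k$, and for $w\in W_k$ we write $F_w=F_{w_1}\circ\dots\circ F_{w_k}$ and $K_w=F_w(K)$.

\begin{thm}\label{thm1}
Let $K$ be a connected fractal square other than $[0,1]^2$ or, more generally, a connected fractal cube of Ahlfors regular conformal dimension less than $2$. There are $n\geq1$, weights $\rho_a\geq2$ and a resistance form $(\mcE,\mcF)$, whose resistance metric $R$ induces the topology of $K$, such that
\[\mcE(f)=\sum_{a\in W_n}\rho_a\,\mcE(f\circ F_a),\qquad f\in\mcF.\]
Let $\mu$ be the self-similar measure with weights $\rho_a^{-s}$, where $\sum_a\rho_a^{-s}=1$. Then $(\mcE,\mcF)$ is a strongly local regular Dirichlet form on $L^2(K,\mu)$. It has a continuous heat kernel, which for $0<t\leq1$ satisfies
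\begin{equation}\label{hk}
\begin{aligned}
p_t(x,y)&\leq Ct^{-\frac{s}{s+1}}\exp\Big(-c\big(R(x,y)^{s+1}/t\big)^{1/s}\Big),\\
p_t(x,y)&\geq ct^{-\frac{s}{s+1}}\qquad\text{if }R(x,y)^{s+1}\leq ct.
\end{aligned}
\end{equation}
\end{thm}

This follows from an exact criterion, valid for all $1<p<\infty$. Write $\osc(g;Y)=\sup_Yg-\inf_Yg$, and set
\[\mcA_p=\Big\{g\in C(K):\ \lim_{k\to\infty}\sum_{w\in W_k}\osc(g;K_w)^p=0\Big\}.\]
Self-similar $p$-resistance forms are defined in Definition \ref{def31}. The definition allows passing to an iterate.

\begin{thm}\label{thm2}
A connected fractal cube $K$ carries a self-similar $p$-resistance form if and only if $\mcA_p$ separates the points of $K$. This is the case whenever $p$ exceeds the Ahlfors regular conformal dimension of $K$, and in particular whenever $p>\log\#\mcD/\log b$.
\end{thm}

The same proof extends Peirone's theorem to all $p$ and to Kigami's full class of p.c.f. sets.

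\begin{thm}\label{thm3}
Every connected p.c.f. self-similar set with more than one point carries a self-similar $p$-resistance form, for every $1<p<\infty$. In particular, some iterate of it has a regular harmonic structure.
\end{thm}

Our method is related to the work of Cao, Ha\ss ler, Qiu, Sandine and Strichartz \cite{CHQSS} on Misiurewicz-Sierpinski Julia sets. Following Sabot, they group the vertices into classes and compare the energy inside the classes with the energy of the quotient network. Their decisive strict inequality comes from passing to a cell in which the flow has only two terminals. Our construction has analogues of both devices, with two differences.
\vspace{0.15cm}

1. In \cite{CHQSS} the weights are given, and the possible classes have to be found. Here we choose the classes, which we call \emph{nodes}, and give them very large weights. The quotient network then controls the renormalization.

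2. We arrange that nodes communicate only two at a time, through \emph{gates} that stay away from the cell boundaries. A two-terminal network is described by one number, which bounds the energy from above and from below. This takes the place of symmetry. The gates are adjusted simultaneously by Brouwer's theorem.
\vspace{0.15cm}

Large weights on selected cells were used for finitely ramified sets in \cite{HMT,Pe1}. Averaging discrete energies goes back to \cite{KZ}, see also \cite{CGQ}. Our use of partitions of unity and of weak monotonicity follows \cite{Ki3}.

The weights we obtain are neither explicit nor canonical. In general they cannot be taken equal (Example \ref{ex}), and we do not know when $n=1$ is possible. We also do not treat Dirichlet forms for which points are polar.

The paper is arranged as follows. Section 2 contains the geometry, in particular the construction of nodes and gates. In Section 3 we prove two renormalization estimates, choose the weights, deduce Theorems \ref{thm1} and \ref{thm2}, and give an example. Section 4 deals with p.c.f. sets.

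Throughout, $1<p<\infty$ is fixed, and ``near $Y$'' means ``on a neighbourhood of $Y$ in $K$''.

\section{The cell structure of fractal cubes}\label{sec2}
Let $K$ be a connected fractal cube. By Hata's theorem \cite{Ha} it is locally connected, so nearby points are joined by arcs of uniformly small diameter. We call $K_w$, $w\in W_k$, a \emph{$k$-cell}, and write $w\sim w'$ if $w,w'\in W_k$ and $K_w\cap K_{w'}\neq\emptyset$. In that case $K_{w'}=K_w+b^{-k}e$ for an \emph{offset} $e\in\{-1,0,1\}^d$. So each word has at most $q=3^d$ neighbours, itself included. The $k$-cells meeting a given continuum form a connected family under $\sim$. Put
\[\partial K=K\cap\bigcup_{z\in\Z^d\setminus\{0\}}(K+z).\]
Then $K_w\cap K_{w'}\subset F_w(\partial K)$ for distinct $w,w'\in W_k$.

The \emph{star} of $K_v$, $v\in W_k$, is the union of the $k$-cells meeting $K_v$. We denote by $K_v^*$ the union of the $k$-cells disjoint from $K_v$. Two words $v,v'$, possibly of different lengths, have the same \emph{type} if there is a bijection $w\mapsto w'$ between their neighbours, with $v\mapsto v'$, such that the maps $F_{w'}\circ F_w^{-1}$ glue to a bijection of the stars matching the points of $K_v^*$ with those of $K_{v'}^*$. The type of $v$ is determined by which positions $K_v+b^{-k}e$, $e\in\{-2,\dots,2\}^d$, are occupied by cells. We fix a finite set $\mcR$ of words representing all types.

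The first lemma is standard; compare \cite{RZ}.

\begin{lemma}\label{contact}
There is a finite set $A\subset K$ such that $A\subset\bigcup_iF_i(A)$, and $F_w(A)\cap F_{w'}(A)\neq\emptyset$ whenever $w\sim w'$.
\end{lemma}
\begin{proof}
For each $e\in\Z^d\setminus\{0\}$ with $K\cap(K+e)\neq\emptyset$, choose digits $i,i'$ with $K_i\cap(K_{i'}+e)\neq\emptyset$, and put $e'=be+i'-i$. Then $e'\neq0$ and $K\cap(K+e')\neq\emptyset$. The finite contracting system $x_e=F_i(x_{e'})$ has a unique solution, and it lies in $K$. Moreover $x_e-e=F_{i'}(x_{e'}-e')$, so $x_e-e\in K$ as well. Let $A$ consist of all the points $x_e$ and $x_e-e$. If $w\sim w'$ with offset $e\neq0$, then $F_w(x_e)=F_{w'}(x_e-e)$.
\end{proof}

\begin{lemma}\label{algebra}
(a). Suppose $\mcA_p$ separates points, and let $Y_0,Y_1\subset K$ be disjoint compact sets. Then some $g\in\mcA_p$ with $0\leq g\leq1$ equals $0$ near $Y_0$ and $1$ near $Y_1$.

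(b). If $p$ exceeds the Ahlfors regular conformal dimension of $K$, then $\mcA_p$ separates points.
\end{lemma}
\begin{proof}
(a). $\mcA_p$ is a vector lattice containing the constants, so it is dense in $C(K)$. Approximate a continuous function equal to $-1$ on $Y_0$ and to $2$ on $Y_1$, and truncate.

(b). Let $\sigma$ be a metric quasisymmetric to the Euclidean one and Ahlfors regular of dimension $\alpha<p$. For $w\in W_k$ choose $x_w\in K_w$. By quasisymmetry, the Euclidean ball $K\cap B(x_w,2\sqrt d\,b^{-k})$ contains a $\sigma$-ball of radius $c\diam_\sigma K_w$. These Euclidean balls have bounded overlap, so $\sum_{w\in W_k}(\diam_\sigma K_w)^\alpha\leq C$. Since $\max_w\diam_\sigma K_w\to0$, every $\sigma$-Lipschitz function lies in $\mcA_p$.
\end{proof}

By a \emph{tree} we mean a finite tree embedded in $K$, with arcs as edges and with $A$ among its vertices. One is obtained by attaching the points of $A$ successively. We first show that an edge can always be led off $\partial K$.

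\begin{lemma}\label{detour}
Let $\alpha$ be an arc in the interior of an edge of a tree $\Sigma$, and let $O$ be a neighbourhood of $\alpha$. Then $\alpha$ can be replaced by an arc in $O$ which has the same endpoints and is not contained in $\partial K$, in such a way that the result is again a tree.
\end{lemma}
\begin{proof}
Let $\nu(\alpha)$ be the largest number of coordinates that are simultaneously constant, with values in $\{0,1\}$, on some subarc of $\alpha$. Assume $\alpha\subset\partial K$. By Baire's theorem, a subarc $\alpha_0$ lies in $K\cap(K+z)$ for some $z\neq0$. The coordinates in the support of $z$ are constantly $0$ or $1$ on $\alpha_0$, so $\nu(\alpha)\geq1$. It suffices to modify $\alpha$ inside $O$ so that it acquires a subarc with a smaller value of $\nu$. We can then repeat the operation on that subarc, at most $d$ times.

\smallskip
\noindent\textbf{Step 1.} \emph{A subarc has parallel copies in $K$.} Consider the subarcs $\beta\subset\alpha_0$ such that
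\[\beta\subset K_w\cap(K_w+b^{-k}e)\]
for some $k\geq0$, some $w\in W_k$, and some $e\in\{-1,0,1\}^d$ agreeing with $z$ on the support of $z$. Choose one for which the support of $e$ is as large as possible.

Let $l\geq k$. Subdividing both sets above, we see that each $x\in\beta$ lies in a set $K_{w'}\cap(K_{w'}+b^{-l}e')$, where $w'\in W_l$ and $e'$ agrees with $e$ on the support of $e$. By maximality, none of these finitely many closed sets with $e'\neq e$ contains a subarc of $\beta$. Hence $x-b^{-l}e\in K$ for a dense set of $x\in\beta$. Therefore
\[\beta+v_l\subset K\quad\text{for all }l\geq k,\qquad\text{where }v_l=-b^{-l}e.\]
The coordinates in the support of $e$ are constant on $\beta$, so $\beta+v_l$ is disjoint from $\beta$. For large $l$, none of these coordinates equals $0$ or $1$ on $\beta+v_l$. The other coordinates are unchanged, so $\nu(\beta+v_l)<\nu(\alpha)$.

\smallskip
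\noindent\textbf{Step 2.} \emph{Rerouting.} Let $\beta_0$ be an arc in the interior of $\beta$, with endpoints $x,y$. For large $l$, the arc $\beta_0+v_l$ lies in $O$ and misses $\Sigma$. Join $x$ to $x+v_l$, and $y$ to $y+v_l$, by small arcs in $K$. For large $l$ these two arcs are disjoint, lie in $O$, and meet $\Sigma$ only in the interior of $\beta$. From each of them keep the part between its last point in $\Sigma$ and its next point in $\beta_0+v_l$. Together with a nondegenerate subarc of $\beta_0+v_l$, these parts form an arc that meets $\Sigma$ only in its two endpoints. Substitute it for the subarc of $\beta$ between those endpoints.
\end{proof}

\begin{definition}\label{skeleton}
A \emph{skeleton} is a tree together with finitely many pairwise disjoint closed arcs, called \emph{gates}, each lying in the interior of an edge and disjoint from $\partial K$. Removing the interiors of the gates leaves finitely many disjoint continua, called \emph{nodes}. Each gate $J$ meets exactly two nodes, its \emph{ends} $N_J^0$ and $N_J^1$. We write $N$ for the union of the nodes, so that $A\subset N$, and put $\widehat N=K\cap(N+\Z^d)$.
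\end{definition}

Nodes of different cells may touch one another in a complicated way. The next proposition says that they need not form long chains.

\begin{proposition}\label{propskel}
Suppose $\mcA_p$ separates points. There is a skeleton with the following property. For each $v\in\mcR$, say $v\in W_k$, there is $g_v\in\mcA_p$ with $0\leq g_v\leq1$ which equals $1$ near $K_v$, equals $0$ near $K_v^*$, and is locally constant near $\bigcup_{w\in W_k}F_w(\widehat N)$.
\end{proposition}
\begin{proof}
Given a skeleton and $\varepsilon>0$, there is another skeleton whose nodes have diameter less than $\varepsilon$ and lie within distance $\varepsilon$ of the old nodes. Indeed, cut the old nodes into pieces of diameter less than $\varepsilon/3$ at finitely many points, interior to edges and not in gates. Give these points disjoint neighbourhoods of diameter less than $\varepsilon/3$ that miss the gates. Apply Lemma \ref{detour} in each neighbourhood, and take as a new gate a short arc around the resulting point outside $\partial K$.

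Start from any skeleton and repeat this with numbers $\varepsilon_j$. Write $N_j$ for the union of the nodes before the $j$-th repetition. Choose $\varepsilon_j\leq\varepsilon_{j-1}/2$ smaller than one fifth of the distance between any two of these nodes. The closed $2\varepsilon_j$-neighbourhoods $U_j$ of $N_j$ then decrease, and their components have diameter at most $\varepsilon_{j-1}+4\varepsilon_j$. So $U_\infty=\bigcap_jU_j$ is compact and totally disconnected.

Fix $v\in\mcR\cap W_k$. The set
\[Z=\bigcup_{w\in W_k}F_w\big(K\cap(U_\infty+\Z^d)\big)\]
is a finite union of zero-dimensional compact sets, hence zero-dimensional. So $Z$ is a disjoint union of compact sets $Z_0\supset Z\cap K_v^*$ and $Z_1\supset Z\cap K_v$. Lemma \ref{algebra}(a) provides $g_v$ equal to $0$ near $K_v^*\cup Z_0$ and to $1$ near $K_v\cup Z_1$. By compactness, $g_v$ is locally constant near $\bigcup_wF_w(K\cap(U_j+\Z^d))$ for all large $j$. Since $\mcR$ is finite, one $j$ serves for all $v$.
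\end{proof}

Finally, we select the cells that will receive a large weight. Given weights $\rho_a$, $a\in W_n$, we write $\rho_w=\rho_{a_1}\cdots\rho_{a_k}$ for $w=a_1\cdots a_k\in W_n^k$.

\begin{lemma}\label{heavy}
Fix a skeleton. For each $n$, one can declare some of the $n$-cells \emph{heavy} so that the following hold.

(a). Every $n$-cell meeting $N$ is heavy, and every heavy cell meets $N$ or $\partial K$.

(b). The largest distance from a heavy cell to $\widehat N$ tends to $0$ as $n\to\infty$.

(c). Suppose the weights $\rho_a\in[2,M]$ equal $M$ on heavy cells, and equal $2$ on the other cells meeting $\partial K$. Then $\rho_w\leq M^q\rho_{w'}$ whenever $w\sim w'$ in $W_n^k$.
\end{lemma}
\begin{proof}
Let $p_a\in K_a$ be the fixed point of $F_a$. Declare $K_a$ heavy if some $K_{a'}$ with $p_{a'}-p_a\in\Z^d$ meets $N$. If $a'\neq a$ here, then $p_a\in\partial K$, which gives (a). Also $\dist(p_a,N+\Z^d)\leq\sqrt d\,b^{-n}$, so (b) follows by compactness.

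For (c), put $B=b^n$ and identify $a$ with the integer vector for which $F_a(x)=(x+a)/B$. Then $p_a=a/(B-1)$. Let $e_j$ be the offset between the initial segments of $w$ and $w'$ with $j$ letters. We have $e_j=Be_{j-1}+a_j'-a_j$ and $e_j\in\{-1,0,1\}^d$. So a nonzero coordinate of $e_{j-1}$ persists in $e_j$, and $e_j\neq e_{j-1}$ for at most $d$ indices. For every other index, $p_{a_j}-p_{a_j'}=e_j\in\Z^d$. Then either $a_j=a_j'$, or both cells meet $\partial K$ and both or neither are heavy. In each case $\rho_{a_j}=\rho_{a_j'}$.
\end{proof}

\section{Existence of self-similar resistance forms}\label{sec3}
We begin with the class of forms under consideration.

\begin{definition}\label{def31}
A pair $(\mcE,\mcF)$ is a \emph{self-similar $p$-resistance form} on $K$ if, for some $n\geq1$ and some weights $\rho_a>1$, $a\in W_n$, the following hold.

\noindent(E1). $\mcF$ is a linear subspace of $C(K)$ that contains the constants and separates points. The functional $\mcE^{1/p}$ is a seminorm on $\mcF$ vanishing on constants, and $\mcF$ modulo constants is complete. If $p=2$, then $\mcE$ is a quadratic form.

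\noindent(E2). $\osc(f;K)^p\leq C\mcE(f)$ for all $f\in\mcF$.

\noindent(E3). If $f\in\mcF$ and $\psi:\mathbb R\to\mathbb R$ is $1$-Lipschitz, then $\psi\circ f\in\mcF$ and $\mcE(\psi\circ f)\leq\mcE(f)$.

\noindent(E4). A function $f\in C(K)$ lies in $\mcF$ if and only if every $f\circ F_a$ does, and then $\mcE(f)=\sum_{a\in W_n}\rho_a\mcE(f\circ F_a)$.
\end{definition}

The goal of this section is the following.

\begin{theorem}\label{main}
If $\mcA_p$ separates points, then $K$ carries a self-similar $p$-resistance form with weights $\rho_a\geq2$. Moreover, there is $C$ such that for all $k$ and all $v\in W_n^k$:

(a). $\rho_w\leq C\rho_v$ for all $w\sim v$;

(b). some $\varphi_v\in\mcF$ equals $1$ on $K_v$, vanishes on $K_v^*$, and has $\mcE(\varphi_v)\leq C\rho_v$.
\end{theorem}

We fix a skeleton and functions $g_v$ as in Proposition \ref{propskel}, and let $m$ be the number of gates. Constants $C$ depend only on $K$, $p$ and these choices. Constants $C_n$ may also depend on $n$, and constants $C_M$ on $n$ and $M$.

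\subsection{The renormalization map}
A \emph{graph energy} is a functional
\[Q(f)=\sum_{x,y\in V}c_{x,y}|f(x)-f(y)|^p,\]
with $V\subset K$ finite and $c_{x,y}\geq0$. It is defined for all functions $f:K\to\mathbb R$, continuous or not. Our basic example is $D(f)=\sum_{x,y\in A}|f(x)-f(y)|^p$. We measure $Q$ from above by the cost of cutting off a cell:
\[u(Q)=\sup_{k\geq0,\ v\in W_k}\ \min\Big\{\sum_{w\in W_k}Q(\varphi\circ F_w):\ 0\leq\varphi\leq1,\ \varphi|_{K_v}=1,\ \varphi|_{K_v^*}=0\Big\}.\]
Only the terms with $w\sim v$ contribute, and the minimum depends only on the type of $v$. So the supremum may be taken over $v\in\mcR$. The functional $u$ is increasing and homogeneous in $Q$. Also, with $C_0=q(\#A)^2$,
\begin{equation}\label{addD}
u(\tau D+Q)\leq\tau C_0+u(Q),\qquad\tau\geq0.
\end{equation}

\begin{lemma}\label{interp}
Let $Q$ be a graph energy and $c:W_k\to\mathbb R$, and put $o_w=\max_{w'\sim w}|c_{w'}-c_w|$. There is a function $\tilde c:K\to[\min c,\max c]$ such that, for all $w\in W_k$,
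\[|\tilde c-c_w|\leq o_w\ \text{ on }K_w,\qquad Q(\tilde c\circ F_w)\leq Cu(Q)\,o_w^p.\]
\end{lemma}
\begin{proof}
Let $\varphi_w$ be minimizers in the definition of $u(Q)$, and put $\tilde c=\sum_wc_w\varphi_w/\sum_w\varphi_w$. On $K_w$ we have $\varphi_w=1$ and
\[\tilde c-c_w=\sum_{w'\sim w}(c_{w'}-c_w)\varphi_{w'}\Big/\sum_{w'\sim w}\varphi_{w'}.\]
This is bounded by $o_w$, and it is a $Co_w$-Lipschitz function of the at most $q$ variables $\varphi_{w'}$.
\end{proof}

Given $g\in C(K)$, apply the lemma with $c_w$ a value of $g$ on $K_w$. We call the result the \emph{level-$k$ approximation} $g^\sharp$ of $g$ for $Q$. It equals $g$ on every $k$-cell on whose star $g$ is constant, and
\begin{equation}\label{sharp}
\sum_{w\in W_k}Q(g^\sharp\circ F_w)\leq Cu(Q)\sum_{w\in W_k}\osc(g;K_w)^p.
\end{equation}

Choose $\delta>0$ so that each gate $J$ is at distance more than $4\delta$ from $\partial K$, from the other gates, and from all nodes except its ends. By Lemma \ref{algebra}(a), there are functions $\zeta_J,\chi_J\in\mcA_p$ with values in $[0,1]$ such that
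\begin{itemize}
\item $\zeta_J=1$ near $J$, and $\zeta_J=0$ outside the $\delta/2$-neighbourhood of $J$;
\item $\chi_J=0$ near $N_J^0$, and $\chi_J=1$ near $N_J^1$.
\end{itemize}
Write $I=W_n$, and define the \emph{zone} of $J$ and its \emph{terminals} by
\[I_J=\{a\in I:\dist(K_a,J)<\delta\},\qquad T_J^i=\{a\in I_J:K_a\cap N_J^i\neq\emptyset\},\quad i=0,1.\]
Both terminals are nonempty. By Proposition \ref{propskel} and Lemma \ref{heavy}(a),(b), the following hold for all large $n$.
\vspace{0.1cm}

\noindent(N1). Cells in different zones are disjoint, and no cell in a zone meets $\partial K$. The heavy cells in $I_J$ are exactly those in $T_J^0\cup T_J^1$.

\noindent(N2). $\zeta_J=1$ on the star of each $n$-cell meeting $J$, and $\zeta_J=0$ on the star of each $n$-cell outside $I_J$. Also $\chi_J=i$ on the star of each cell in $T_J^i$.

\noindent(N3). Let $v\in\mcR\cap W_k$, $w\in W_k$ and $a\in I$. Then $g_v$ is constant on the star of $K_{wa}$ if $K_a$ is heavy, if $w=v$, or if $w\not\sim v$.
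\vspace{0.1cm}

For $M\geq2$ and $\theta=(\theta_J)\in[2,M]^m$, we define the weights
\[\rho_a=\begin{cases}
M,&\text{if }K_a\text{ is heavy},\\
\theta_J,&\text{if }K_a\text{ is not heavy and meets }J,\\
2,&\text{otherwise}.
\end{cases}\]
Lemma \ref{heavy}(c) applies to them. The renormalization map is
\[\Lambda Q(f)=\sum_{a\in I}\rho_aQ(f\circ F_a),\]
and the \emph{conductance of the gate $J$} is
\[c_J(Q)=\min\Big\{\sum_{a\in I_J}\rho_aQ(h\circ F_a):\ h=i\text{ on }K_a\text{ for }a\in T_J^i,\ i=0,1\Big\}.\]
It is increasing in $Q$, and there is a minimizer with $0\leq h\leq1$.

\subsection{The upper estimate}
We show that, up to a small error, $u(\Lambda Q)$ is controlled by the gates.

\begin{lemma}\label{upper}
There are numbers $\eta_n\to0$ and a constant $C_1$ such that, for all large $n$ and all $M$, $\theta$ and $Q$:

(a). $c_J(Q)\leq\eta_nu(Q)$ whenever $\theta_J=2$;

(b). $u(\Lambda Q)\leq C_1\sum_Jc_J(Q)+\eta_nu(Q)$.
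\end{lemma}
\begin{proof}
(a). By (N2), the level-$n$ approximation $\chi_J^\sharp$ is admissible for $c_J(Q)$. Terminal cells contribute nothing, and the other cells of $I_J$ have weight $2$. Now use \eqref{sharp} and $\chi_J\in\mcA_p$.

(b). Fix $v\in\mcR\cap W_k$. Let $g^\sharp$ be the level-$(k+n)$ approximation of $g_v$, and let $\zeta_J^\sharp$ be the level-$n$ approximation of $\zeta_J$. Let $h_J$ be a minimizer for $c_J(Q)$ with values in $[0,1]$. For $w\in W_k$, the function $g_v$ takes a constant value $t_i$ on the continuum $F_w(N_J^i)$. We put $h_{J,w}=t_0+(t_1-t_0)h_J$, and define $\varphi:K\to[0,1]$ by
\[\varphi\circ F_w=\Big(1-\sum_J\zeta_J^\sharp\Big)\,g^\sharp\circ F_w+\sum_J\zeta_J^\sharp\,h_{J,w},\qquad w\in W_k.\]
By (N1) and (N2), the functions $\zeta_J^\sharp$ are nonzero on disjoint sets and vanish on $\partial K$. Thus $\varphi=g^\sharp$ wherever two $k$-cells meet, and $\varphi$ is well defined. By (N3), $\varphi=1$ on $K_v$ and $\varphi=0$ on $K_v^*$.

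We estimate $\rho_aQ(\varphi\circ F_{wa})$ for $w\sim v$ in three cases.

\emph{Case 1: $K_a$ is heavy.} By (N3), $g^\sharp$ is constant on $K_{wa}$. If $a$ lies in a zone $I_J$, then $a\in T_J^i$ for some $i$, and both $g^\sharp\circ F_w$ and $h_{J,w}$ equal $t_i$ on $K_a$. Otherwise every $\zeta_J^\sharp$ vanishes on $K_a$. In either case $\varphi$ is constant on $K_{wa}$, and the term is zero.

\emph{Case 2: $K_a$ is not heavy and meets a gate $J$.} Then $\zeta_J^\sharp=1$ on $K_a$, so the term is at most $\rho_aQ(h_J\circ F_a)$.

\emph{Case 3: all other cells.} Here $\rho_a=2$. If $a\in I_J$, then, since all the functions take values in $[0,1]$,
\[Q(\varphi\circ F_{wa})\leq3^p\big(Q(g^\sharp\circ F_{wa})+Q(\zeta_J^\sharp\circ F_a)+Q(h_J\circ F_a)\big).\]
If $a$ lies in no zone, only the first summand is needed.

Adding up, we obtain
\begin{align*}
\sum_{w\in W_k}\Lambda Q(\varphi\circ F_w)\leq{}&3^pq\sum_Jc_J(Q)\\
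&+C\sum_{w\in W_{k+n}}Q(g^\sharp\circ F_w)+C\sum_J\sum_{a\in I}Q(\zeta_J^\sharp\circ F_a).
\end{align*}
By \eqref{sharp}, the second line is at most $\eta_nu(Q)$ with $\eta_n\to0$, because the finitely many functions $g_v$ and $\zeta_J$ lie in $\mcA_p$.
\end{proof}

From now on we fix $n$ so large that $(C_1m+1)\eta_n\leq\frac12$, and we put $U=2(C_0+C_1m)$.

\subsection{The lower estimate}
Let $A_k=\bigcup_{w\in I^k}F_w(A)$. These sets increase, and their union $A_*$ is dense in $K$. Put
\[E_k(f)=\Lambda^kD(f)=\sum_{w\in I^k}\rho_wD(f\circ F_w).\]
Let $r_k$ be the least constant such that $D\leq r_kE_k$, and let $\bar r_k=\max_{j\leq k}r_j$. We have $r_0=1$, and $r_k<\infty$ by Lemma \ref{contact} and connectedness. Applying the inequality in each cell gives
\begin{equation}\label{mono}
E_j\leq r_kE_{j+k}.
\end{equation}

\begin{lemma}\label{morrey}
For all $k$ and $f$, we have $\osc(f;A_k)^p\leq C_n\bar r_kE_k(f)$.
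\end{lemma}
\begin{proof}
The case $k=0$ is clear. Let $j<k$ and $w\in I^j$. The sets $F_{wa}(A)$, $a\in I$, form a connected family, and all weights are at least $2$. Hence, by \eqref{mono},
\[\osc(f;F_w(A_1))\leq\sum_{a\in I}D(f\circ F_{wa})^{1/p}\leq\#I\,\big(2^{-j}\bar r_kE_k(f)\big)^{1/p}.\]
Each point of $A_k$ is linked to $A_1$ by a chain of overlapping sets $F_w(A_1)$, one for each $j<k$. Now sum over $j$.
\end{proof}

We cannot adjust the gates for all the $E_k$ at once. Instead we adjust them for one member of an increasing sequence. For $0<\tau\leq1$, put
\[S_j=\tau(E_0+\dots+E_j),\qquad\text{so that}\qquad S_{j+1}=\tau D+\Lambda S_j.\]

\begin{lemma}\label{lower}
Let $L\geq1$. Suppose that $u(S_j)\leq U$ for $0\leq j\leq L$, and that each gate satisfies $c_J(S_L)\geq1$ or $\theta_J=M$. Then
\begin{equation}\label{rec}
r_{k+1}\leq\Big(\frac{C_n}{M}+C_M\tau L\Big)\bar r_k+C_M,\qquad0\leq k\leq L,
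\end{equation}
with constants independent of $\theta$, $\tau$, $L$ and $k$.
\end{lemma}
\begin{proof}
Let $E_{k+1}(f)=1$. We have to bound $D(f)$.

\smallskip
\noindent\textbf{Step 1.} \emph{An approximation of $f$ with controlled energy.} Fix $x_0\in A$, and put $c_w=f(F_wx_0)$ for $w\in I^{k+1}$. By Lemma \ref{contact},
\[|c_w-c_{w'}|\leq D(f\circ F_w)^{1/p}+D(f\circ F_{w'})^{1/p}\qquad\text{for }w\sim w'.\]
Therefore $o_w\leq2$ and, by Lemma \ref{heavy}(c), $\sum_w\rho_wo_w^p\leq C_M$. Let $\tilde c$ be given by Lemma \ref{interp} for $Q=S_{L-k}$. The two conclusions of that lemma yield
\[E_{k+1}(\tilde c)\leq C_M,\qquad\Lambda^{k+1}S_{L-k}(\tilde c)\leq C_M.\]
Now $\Lambda S_L=\tau(E_1+\dots+E_k)+\Lambda^{k+1}S_{L-k}$. By \eqref{mono}, $E_j\leq\bar r_kE_{k+1}$ for $1\leq j\leq k$. Hence
\begin{equation}\label{tildec}
\Lambda S_L(\tilde c)\leq C_M(1+\tau L\bar r_k).
\end{equation}

\smallskip
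\noindent\textbf{Step 2.} \emph{The nodes.} Let $Y\subset K$ be a continuum such that all $n$-cells meeting $Y$ have weight $M$. Write $Y'$ for the union of the sets $F_a(A_k)$ over these cells. For each of them $E_k(f\circ F_a)\leq1/M$. By Lemmas \ref{morrey} and \ref{contact},
\begin{equation}\label{node}
\osc(f;Y')\leq\omega:=(C_n\bar r_k/M)^{1/p}.
\end{equation}
This applies to every node $Y$. We choose a value $t(Y)$ of $f$ on $Y'$. Note that $A\cap Y\subset Y'$.

\smallskip
\noindent\textbf{Step 3.} \emph{The gates.} Fix $J$ and write $t_i=t(N_J^i)$. If $\theta_J=M$, then \eqref{node} applies to $N_J^0\cup J\cup N_J^1$, so $|t_1-t_0|\leq\omega$.

Otherwise $c_J(S_L)\geq1$. Let $a\in T_J^i$. Each point of $K_a$ lies in a cell $K_w$ with $w\in I^{k+1}$ beginning with $a$, and $c_w$ is a value of $f$ on $F_a(A_k)$. Hence $|\tilde c-t_i|\leq\omega+2$ on $K_a$. If $\Delta=|t_1-t_0|-2\omega-4$ is positive, then a truncation of an affine function of $\tilde c$, with slope $\pm1/\Delta$, is admissible for $c_J(S_L)$. It follows that $\Delta^p\leq\Lambda S_L(\tilde c)$.

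In all cases $|t_1-t_0|\leq2\omega+4+\Lambda S_L(\tilde c)^{1/p}$. The nodes are connected through the $m$ gates, and they cover $A$. So
\[\osc(f;A)\leq2\omega+m\big(2\omega+4+\Lambda S_L(\tilde c)^{1/p}\big).\]
Together with \eqref{tildec}, this proves \eqref{rec}.
\end{proof}

\subsection{Proof of existence}
We can now choose the weights. Fix $M\geq2$ such that $C_n/M\leq\frac14$ in \eqref{rec}, and let $C_2\geq1$ denote the resulting constant $C_M$ of \eqref{rec}.

\begin{proposition}\label{bounds}
There is $\theta\in[2,M]^m$ such that $\sup_kr_k<\infty$ and $\sup_ku(E_k)<\infty$.
\end{proposition}
\begin{proof}
Let $L\geq1$ and $\tau=1/(4C_2L)$. The numbers $c_J(S_L)$, $r_k$ and $u(E_k)$ depend continuously on $\theta$. Indeed, changing the weights by factors close to $1$ changes each $E_k$ by a factor close to $1$. By Brouwer's theorem, the map
\[\theta\longmapsto\Big(\max\big\{2,\min\{M,\ \theta_J+1-c_J(S_L)\}\big\}\Big)_J\]
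has a fixed point $\theta^{(L)}\in[2,M]^m$. At this point, for every gate,
\begin{equation}\label{compl}
c_J(S_L)>1\ \Longrightarrow\ \theta_J=2,\qquad\qquad c_J(S_L)<1\ \Longrightarrow\ \theta_J=M.
\end{equation}

Let $j\leq L$. If $c_J(S_L)\leq1$, then $c_J(S_j)\leq1$, since $S_j\leq S_L$. Otherwise $\theta_J=2$, and Lemma \ref{upper}(a) applies. So in either case $c_J(S_j)\leq1+\eta_nu(S_j)$. By \eqref{addD} and Lemma \ref{upper}(b),
\[u(S_{j+1})\leq C_0+C_1m+(C_1m+1)\eta_nu(S_j)\leq\tfrac12U+\tfrac12u(S_j).\]
As $u(S_0)\leq C_0$, we obtain $u(S_j)\leq U$ for all $j\leq L$.

This and \eqref{compl} are the hypotheses of Lemma \ref{lower}. So $r_{k+1}\leq\frac12\bar r_k+C_2$, and by induction
\[r_k\leq2C_2,\qquad k\leq L.\]
For $k\leq L/2$, \eqref{mono} now gives
\[S_L\geq\tau\sum_{j=k}^LE_j\geq\frac{\tau L}{4C_2}E_k=\frac{E_k}{16C_2^2}.\]
Hence $u(E_k)\leq16C_2^2U$. Neither bound depends on $L$. By continuity, any limit point of $\theta^{(L)}$ as $L\to\infty$ satisfies both bounds for every $k$.
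\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\theta$ from Proposition \ref{bounds}. From here on, $C$ may depend on $n$ and $M$. Assertion (a) is Lemma \ref{heavy}(c). Put
\[E^*(f)=\sup_kE_k(f),\qquad\mcF=\{f\in C(K):E^*(f)<\infty\}.\]
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and define
\[\mcE(f)=\lim_{k\to\mathcal U}\frac1k\sum_{j<k}E_j(f),\qquad f\in\mcF.\]
By \eqref{mono}, $C^{-1}E^*\leq\mcE\leq E^*$ on $\mcF$.

As a pointwise limit of graph energies, $\mcE$ is the $p$-th power of a seminorm, is quadratic if $p=2$, and satisfies (E3). Property (E4) follows from $E_{j+1}=\Lambda E_j$ and the shift invariance of the limit. Lemma \ref{morrey} gives (E2). Consequently a Cauchy sequence, normalized at one point, converges uniformly. It then converges in $\mcF$, because $E^*$ is lower semicontinuous under pointwise convergence.

It remains to prove (b), which also shows that $\mcF$ separates points. First we note that every $f:A_*\to\mathbb R$ with $E^*(f)<\infty$ extends to an element of $\mcF$. Indeed, Lemma \ref{morrey} applied to $f\circ F_w$ gives
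\[\osc(f;F_w(A_*))^p\leq C2^{-k}E^*(f),\qquad w\in I^k.\]
Two sufficiently close points of $A_*$ lie in sets $F_w(A_*)$ and $F_{w'}(A_*)$ with $w\sim w'$ in $I^k$, and these sets intersect by Lemma \ref{contact}. So $f$ is uniformly continuous.

Let $v\in I^k$. For each $j$, let $\varphi^{(j)}$ be a minimizer for $v$ in the definition of $u(E_j)$. By (a),
\[E_{k+j}(\varphi^{(j)})=\sum_{w\sim v}\rho_wE_j(\varphi^{(j)}\circ F_w)\leq C\rho_v.\]
By \eqref{mono}, $E_l(\varphi^{(j)})\leq C\rho_v$ for all $l\leq k+j$. A subsequence converges pointwise on the countable set $A_*$, and its limit satisfies $E^*\leq C\rho_v$. The continuous extension of this limit is the required function $\varphi_v$.
\end{proof}

\noindent\textbf{Remark.} The generalized contraction property of Kajino and Shimizu \cite{KS} holds for graph energies and passes to pointwise limits. So the form just constructed is also a $p$-resistance form in their sense.

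\begin{proof}[Proof of Theorem \ref{thm2}]
Sufficiency is Theorem \ref{main}. Conversely, (E2) and (E4) give
\[\sum_{w\in W_{kn}}\osc(f;K_w)^p\leq C(\min_a\rho_a)^{-k}\mcE(f),\qquad f\in\mcF.\]
At the levels between $kn$ and $(k+1)n$, the sum is larger by a factor of at most $\#W_n$. So $\mcF\subset\mcA_p$. The last assertion follows from Lemma \ref{algebra}(b), since $K$ is Ahlfors regular of dimension $\log\#\mcD/\log b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A fractal square other than $[0,1]^2$ has dimension less than $2$. So in all cases Lemma \ref{algebra}(b) and Theorem \ref{main} apply with $p=2$. The functions $\varphi_v$ allow us to interpolate arbitrary data on finite sets. With (E1)--(E3), this shows that $(\mcE,\mcF)$ is a resistance form.

Let $x\in K_v$ with $v\in I^k$. If $y$ lies in the star of $K_v$, then (E2), (E4) and Theorem \ref{main}(a) give $R(x,y)\leq C/\rho_v$. If not, then $y\in K_v^*$, and Theorem \ref{main}(b) gives $R(x,y)\geq c/\rho_v$. Hence $R$ induces the topology of $K$. By Theorem \ref{main}(a) and the self-similarity of $\mu$, the star of $K_v$ has measure comparable to $\rho_v^{-s}$. Since the weights lie in $[2,M]$, we conclude that
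\begin{equation}\label{vol}
\mu(B_R(x,r))\asymp r^s,\qquad0<r\leq1.
\end{equation}
The space $\mcF$ is a point-separating vector lattice containing the constants, so it is dense in $C(K)$. If $f$ is constant near the support of $g$, then one of $f,g$ is constant on each sufficiently small cell, and (E4) gives $\mcE(f,g)=0$. So $(\mcE,\mcF)$ is a strongly local regular Dirichlet form on $L^2(K,\mu)$.

Finally, a local regular resistance form on a compact connected space, with a measure satisfying \eqref{vol}, has a continuous heat kernel obeying \eqref{hk}. This is a theorem of Kumagai \cite{Ku}; see also \cite[Theorem 15.10]{Ki2}.
\end{proof}

\subsection{An example}
Unequal weights are needed even for simple fractal squares.

\begin{example}\label{ex}\upshape
Let $b=5$ and $\mcD=\{(i,j):i=2\text{ or }j\in\{1,3\}\}$. Then $K$ is connected, and horizontally adjacent cells meet in Cantor sets. Theorem \ref{thm1} applies. We claim that no self-similar $2$-resistance form on $K$ has all its weights equal, whatever the value of $n$. Suppose they all equal $\rho$.

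The set $K$ meets the bottom and top sides of the square only at $(\frac12,0)$ and $(\frac12,1)$. Let $\kappa>0$ be the infimum of $\mcE(h)$ over $h\in\mcF$ with values $0$ and $1$ at these points. At level $n$, the $3^n$ rows with all digits in $\{0,2,4\}$ contain one cell each. Put a copy of $3^{-n}h$, plus a constant, on each of these cells, and extend continuously by constants on the other rows. By (E4), $\kappa\leq\rho3^{-n}\kappa$. So $\rho\geq3^n$.

On the other hand, take $f\in\mcF$ equal to $0$ on the left side and to $1$ on the right side. At level $kn$ there are $2^{kn}$ full rows, each a chain of $5^{kn}$ cells. By (E2), (E4) and the Cauchy--Schwarz inequality, $\mcE(f)\geq c\rho^k(2/5)^{kn}$ for all $k$. So $\rho\leq(5/2)^n$, a contradiction.
\end{example}

\section{Other self-similar sets: the p.c.f. case}
The proof of Theorem \ref{main} used the lattice structure only through the following facts from Section \ref{sec2}:
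\begin{itemize}
\item the diameters of the cells tend to $0$, and distinct cells meet inside $F_w(\partial K)$;
\item the number of neighbours is bounded, and there are finitely many types;
\item Lemmas \ref{contact}, \ref{algebra}(a) and \ref{heavy}, and Proposition \ref{propskel}.
\end{itemize}
We now verify these for a connected p.c.f. self-similar structure $(K,\{F_i\})$ with more than one point. Let $V_0$ be its boundary, and put $V_k=\bigcup_{w\in W_k}F_w(V_0)$. We use the following standard properties, see \cite{Ki1}. The space $K$ is locally connected, and the number of $k$-cells containing a point is uniformly bounded. Moreover, $V_0\subset V_1$ and $F_i^{-1}(V_0)\subset V_0$, and $K_w\cap K_{w'}=F_w(V_0)\cap F_{w'}(V_0)$ for distinct $w,w'\in W_k$.

\begin{lemma}\label{pcf}
On a connected p.c.f. self-similar set, $\mcA_p$ separates points for every $p>1$.
\end{lemma}
\begin{proof}
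For $x\in V_0$, let $P_j(x)$ be the union of the $j$-cells containing $x$. It is a closed neighbourhood of $x$, with a bounded number of boundary points. Given $T$, choose $j_1<\dots<j_T$ so that the sets $P_{j_1}(x)$ are pairwise disjoint and each $P_{j_{t+1}}(x)$ lies in the interior of $P_{j_t}(x)$. For $f:V_0\to\mathbb R$, put
\[Hf=\min f+\sum_{x\in V_0}\big(f(x)-\min f\big)\frac1T\sum_{t=1}^T1_{P_{j_t}(x)}.\]
This extends $f$ and has the same maximum and minimum. The sets $P_{j_t}(x)$ have disjoint boundaries, with at most $CT$ points in all. For large $l$, each $l$-cell contains at most one of these points. Since cells are connected,
\[\sum_{w\in W_l}\osc(Hf;K_w)^p\leq CT^{1-p}\osc(f;V_0)^p.\]
Fix $T$ with $CT^{1-p}\leq\frac12$, and then fix $l$.

Start from any function on some $V_{kl}$. Extend it to $V_{(k+1)l}$ by applying $H$ in each cell, and repeat. At each step the sum of the $p$-th powers of the oscillations over the cells is at least halved, and the range in each cell is preserved. So we obtain a uniformly continuous function, whose extension to $K$ lies in $\mcA_p$. Any two distinct points lie in disjoint $kl$-cells for some $k$, and we may start with the values $0$ and $1$ on these two cells.
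\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $A=\partial K=V_0$ and $\widehat N=N$. Lemma \ref{contact} holds, the number of neighbours is bounded by some $q$, and the proof of Lemma \ref{algebra}(a) is unchanged. The type of a word $v$ is determined by the identifications among at most $q$ copies of $V_0$, and by which of these points lie in $K_v^*$. So there are finitely many types.

Lemma \ref{detour} is trivial, because no arc lies in the finite set $\partial K$. Proposition \ref{propskel} follows as before, taking the neighbourhoods $U_j$ in $K$ and writing $U_j$ in place of $K\cap(U_j+\Z^d)$.

Declare a cell heavy if it meets $N$. Parts (a) and (b) of Lemma \ref{heavy} are clear. For (c), let $w\sim w'$ be distinct words in $W_n^k$. After the first position at which they differ, each letter of either word labels a cell meeting $V_0\subset N$, and so has weight $M$. Hence $\rho_w\leq M\rho_{w'}$.

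By Lemma \ref{pcf}, the proof of Theorem \ref{main} applies and gives a self-similar $p$-resistance form. Let $p=2$. By (E4), the trace of this form to $V_0$ is a fixed point of the renormalization map of $\{F_a\}_{a\in W_n}$, with resistance weights $1/\rho_a\leq\frac12$. This is a regular harmonic structure.
\end{proof}

\end{document}
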